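\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{mcor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ntr}{\overline{\operatorname{tr}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The Chern-Lashof theorem for symmetric spaces]{Flat Connections and the Chern-Lashof Theorem for Symmetric Spaces of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the total curvature inequality of Willmore and Saleemi in every simply connected symmetric space of nonpositive curvature, in all dimensions and codimensions, and we determine the equality case for submanifolds of dimension at least two. The proof obtains the Gaussian weight of the Mathai-Quillen formalism from the Bismut-Zhang form of a flat, non-metric connection. It yields a more general inequality, from which we also derive a sharp logarithmic Sobolev inequality on submanifolds.
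\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a closed connected manifold of dimension $d$ immersed in $\R^n$, where $1\le d\le n-1$. Denote by $N\Sigma$ its normal bundle, by $S\Sigma$ its unit normal bundle and by $\II$ its second fundamental form. For $\eta\in N\Sigma$, put $A_\eta=-\la\II,\eta\ra$. A classical theorem of Chern and Lashof \cite{CL} says that the total absolute curvature
\begin{equation*}
\tau(\Sigma)=\frac{1}{\vol(S^{n-1})}\int_{S\Sigma}|\det A_\nu|
\end{equation*}
satisfies
\begin{equation}\label{CL}
\tau(\Sigma)\ge 2,
\end{equation}
with equality exactly when $\Sigma$ is embedded as a convex hypersurface of a $(d+1)$-dimensional affine subspace. The inequality holds because every linear function has a maximum and a minimum on $\Sigma$, so that the Gauss map covers the sphere twice.

The definition of $\tau$ makes sense in any ambient Riemannian manifold $M^n$. The problem of extending (\ref{CL}) to Cartan-Hadamard manifolds goes back to Willmore and Saleemi \cite{WS} in 1966. For a closed convex hypersurface $\Gamma$ with Gauss-Kronecker curvature $GK$, it asks whether
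\begin{equation}\label{TC}
\int_\Gamma GK\ge \vol(S^{n-1}).
\end{equation}
In this form the question was also raised by Gromov (cf. \cite{BGS}). Kleiner \cite{Kl} used (\ref{TC}) to prove the Euclidean isoperimetric inequality in three-dimensional Cartan-Hadamard manifolds, and Ghomi and Spruck \cite{GS} extended this reduction to all dimensions. We refer to \cite{GS} for the history of the problem.

For $n\le3$, (\ref{TC}) follows from the Gauss-Bonnet theorem, and it is also known in hyperbolic space. Recently Ghomi \cite{Gh} deduced it from the Gauss-Bonnet-Chern formula when the curvature tensor has large nullity. For symmetric spaces, Koike \cite{Ko} obtained an inequality of Chern-Lashof type with additional curvature terms, and Li, Lin and Xu \cite{LLX} obtained a lower bound whose constant decays exponentially with the diameter of the hypersurface.

To our knowledge, however, the sharp inequality has remained open for symmetric spaces in general. The difficulty is that there is no Gauss map. The Gauss-Bonnet-Chern formula is the natural substitute, but it expresses the difference between the two sides of (\ref{TC}) through polynomials of all degrees in the curvature of $M$, and their signs compete as soon as $n\ge4$.

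Our approach is loosely motivated by an idea in the work of Feng and Li \cite{FL} on Finsler manifolds, which builds on Feng and Zhang \cite{FZ}. In the Gaussian formalism of Mathai and Quillen \cite{MQ}, the connection need not preserve the metric. One may choose it for the simplicity of its curvature, and its failure to be metric is then recorded by the Bismut-Zhang form $\Theta$. Our argument concerns an inequality rather than a characteristic number. We too use a non-metric connection, a flat one, so that fibres over different points can be compared with no curvature correction. On high tensor powers of the flat bundle, $\Theta$ itself turns into the Gaussian variable. This leads to the following result, in which a \emph{flat} is a totally geodesic submanifold isometric to a Euclidean space.

\begin{theo}\label{main}
Let $M^n$ be a simply connected symmetric space of nonpositive sectional curvature, and let $\Sigma$ be a closed connected manifold of dimension $d\geq 1$ smoothly immersed in $M$. Then
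\begin{equation*}
\tau(\Sigma)\ge2 .
\end{equation*}
If $d\ge2$, equality holds if and only if $\Sigma$ is embedded as a convex hypersurface of a $(d+1)$-dimensional flat. Every smooth closed convex hypersurface of $M$ satisfies (\ref{TC}), and the inequality is strict unless $M$ is Euclidean.
\end{theo}

There is no restriction on the rank of $M$, on its Euclidean factor, or on the scales of its irreducible factors. The inequality is the case $u=0$ of a statement about functions on $\Sigma$. We use the same letter for a point of $\Sigma$ and its image in $M$, and we write $\log_x$ for the inverse of the exponential map of $M$ at $x$. For $u\in C^\infty(\Sigma)$, define the contact set
\begin{equation}\label{contact}
\cC_u=\big\{(x,\eta)\in N\Sigma:\ \la\nabla u(x)+\eta,\log_xy\ra\le u(y)-u(x)\ \text{ for all }y\in\Sigma\big\}.
\end{equation}

\begin{theo}\label{gauss}
Let $M$ and $\Sigma$ be as in Theorem \ref{main}, and let $u\in C^\infty(\Sigma)$. Then $\nabla^2u+A_\eta\ge0$ on $\cC_u$, and
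\begin{equation}\label{G}
\frac{1}{(2\pi)^{n/2}}\int_{\cC_u}e^{-\frac12\left(|\nabla u|^2+|\eta|^2\right)}\det\big(\nabla^2u+A_\eta\big)\,d\eta\,d\vol_\Sigma\ \ge\ 1 .
\end{equation}
\end{theo}

In Euclidean space, (\ref{G}) is an equality. Our proof uses the symmetry of $M$ in an essential way, and we make no claim about general Cartan-Hadamard manifolds.

Several other ideas come from earlier work. The dimension count in Section 2 was suggested by Demailly's holomorphic Morse inequalities \cite{De} and Berman's description of them by envelopes \cite{Be}. High powers of flat bundles were studied by Bismut, Ma and Zhang \cite{BMZ}. Lemma \ref{clt} is a case of the tracial central limit theorem (cf. \cite{Ku}), and Lemma \ref{major} is a known property of the Loewner order (cf. \cite{St}). We include the short proofs of both.

Section 1 introduces the flat bundle and computes the limit of its Bismut-Zhang form. In Section 2 we prove a version of Theorem \ref{gauss} for finite sets of points. Section 3 passes from finite sets to submanifolds by a localization, using one estimate that is postponed to the Appendix. Section 4 contains the proof of Theorem \ref{main} and two further applications.

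\section{Flat bundles and the Gaussian measure}

We recall how a symmetric space is described by a flat bundle with a non-parallel metric, and then study the tensor powers of this bundle. Throughout, $\ntr$ is the trace divided by the dimension, $\|B\|_2^2=\ntr(B^*B)$, and $\gamma$ is the standard Gaussian probability measure on a Euclidean vector space.

\subsection{Symmetric spaces and the Bismut-Zhang form}

Let $P_N=SL_N(\R)/SO(N)$ be the space of inner products on $\R^N$ with determinant one. The bundle $E=P_N\times\R^N$ carries the trivial flat connection $\nabla^E$ and a tautological metric $h$, whose value $h_x$ at $x$ is the inner product $x$. Its Bismut-Zhang form is
\begin{equation*}
\Theta=h^{-1}\nabla^Eh .
\end{equation*}
For $w\in T_xP_N$, the endomorphism $\Theta(w)$ is trace-free and self-adjoint for $h_x$. The connection $\nabla^E+\frac12\Theta$ preserves $h$ and has curvature $-\frac14\Theta\wedge\Theta$ (cf. \cite{BZ}, \cite{FL}).

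We give $P_N$ the symmetric metric $g$ defined by
\begin{equation}\label{metric}
\la w,w'\ra=\ntr\big(\Theta(w)\Theta(w')\big).
\end{equation}
Its geodesics through $x$ are the curves $t\mapsto h_x(\cdot,e^{t\Theta(w)}\cdot)$. Therefore, for all $x,y\in P_N$,
\begin{equation}\label{transport}
h_y=h_x\big(\cdot,\exp\Theta(\log_xy)\,\cdot\big).
\end{equation}

Every irreducible symmetric space of noncompact type is homothetic to a complete totally geodesic submanifold of some $P_N$ (cf. \cite[Section 2.6]{Eb}). The same is true of a line, which is a geodesic in $P_2$. By the de Rham decomposition, any $M$ as in Theorem \ref{main} is thus a complete totally geodesic submanifold of a product
\begin{equation}\label{product}
(P_{N_1},c_1g)\times\cdots\times(P_{N_s},c_sg),\qquad c_1,\ldots,c_s>0 .
\end{equation}

\begin{lem}\label{embed}
If $c_1,\ldots,c_s$ are integers, then the product (\ref{product}) embeds isometrically in some $P_N$ as a complete totally geodesic submanifold.
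\end{lem}

\begin{proof}
Send $(h_1,\ldots,h_s)$ to $h_1^{\otimes c_1}\otimes\cdots\otimes h_s^{\otimes c_s}$. The form $\Theta$ of this tensor product is the sum of the forms of the individual tensor factors. The summands commute, so geodesics are mapped to geodesics. They are trace-free, so the cross terms in (\ref{metric}) vanish and the induced metric is the one in (\ref{product}).
\end{proof}

\subsection{Tensor powers}

The flat bundle $E^{\otimes k}$, with the metric $h^{\otimes k}$, has Bismut-Zhang form $\sqrt k\,\Theta_k$, where
\begin{equation*}
\Theta_k(w)=\frac1{\sqrt k}\sum_{a=1}^k1^{\otimes(a-1)}\otimes\Theta(w)\otimes1^{\otimes(k-a)} .
\end{equation*}
From (\ref{metric}) and (\ref{transport}) we get
\begin{equation}\label{power}
\|\Theta_k(w)\|_2=|w|,\qquad
h_y^{\otimes k}=h_x^{\otimes k}\big(\cdot,\exp\big(\sqrt k\,\Theta_k(\log_xy)\big)\,\cdot\big).
\end{equation}

\begin{lem}\label{clt}
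Let $w_1,\ldots,w_m\in T_xP_N$ and $f_1,\ldots,f_m\in C_c^\infty(\R)$. Then
\begin{equation}\label{limit}
\lim_{k\to\infty}\ntr\big(f_1(\Theta_k(w_1))\cdots f_m(\Theta_k(w_m))\big)=\int_{T_xP_N}\prod_{j=1}^mf_j(\la\xi,w_j\ra)\,d\gamma(\xi).
\end{equation}
\end{lem}

\begin{proof}
Fix real numbers $t_1,\ldots,t_m$ and put $w=\sum_jt_jw_j$. The normalized trace is multiplicative on tensor products. Expanding the exponentials to second order, and using $\ntr\,\Theta(w_j)=0$ and (\ref{metric}), we find
\begin{align*}
\ntr\big(e^{it_1\Theta_k(w_1)}\cdots e^{it_m\Theta_k(w_m)}\big)
&=\Big[\ntr\big(e^{it_1\Theta(w_1)/\sqrt k}\cdots e^{it_m\Theta(w_m)/\sqrt k}\big)\Big]^k\\
&=\Big[1-\frac{|w|^2}{2k}+O(k^{-3/2})\Big]^k .
\end{align*}
This tends to $e^{-|w|^2/2}=\int e^{i\la\xi,w\ra}d\gamma(\xi)$. The left hand side is the normalized trace of a unitary operator, so its modulus is at most one. Now (\ref{limit}) follows from Fourier inversion and dominated convergence.
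\end{proof}

\begin{remark}
The measure $\gamma$ is the weight in the Mathai-Quillen Thom form. The curvature of $P_N$ is carried by the commutators $[\Theta_k(w),\Theta_k(w')]$, whose $\|\cdot\|_2$-norms are $O(k^{-1/2})$. This is why no curvature term survives in (\ref{limit}), although (\ref{power}) is exact for every $k$.
\end{remark}

\section{An inequality for exterior angles}

In this section we prove the discrete form of our inequality. Flatness allows us to regard the metrics at finitely many points as quadratic forms on one vector space. We compare them there by linear algebra, and then let $k$ tend to infinity.

\subsection{Minimal majorants}

The following lemma replaces the existence of a maximum of a linear function.

\begin{lem}\label{major}
Let $Q_1,\ldots,Q_r$ be positive definite quadratic forms on a finite dimensional real vector space $W$. Then there are subspaces $V_1,\ldots,V_r$ which span $W$ and satisfy
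\begin{equation*}
Q_j(v)\le Q_i(v)\qquad\text{for all }i,j\text{ and all }v\in V_i .
\end{equation*}
\end{lem}

\begin{proof}
Fix a basis of $W$. Among all quadratic forms $Q$ with $Q\ge Q_j$ for every $j$, choose one of least trace. It exists because these forms make up a nonempty closed set of positive forms. Let $V_i$ be the kernel of the semidefinite form $Q-Q_i$. On $V_i$ we have $Q_i=Q\ge Q_j$.

Suppose that a nonzero linear functional $\ell$ vanishes on every $V_i$. Since $Q-Q_i$ is positive definite on $W/V_i$, there is an $\varepsilon>0$ with $\varepsilon\ell^2\le Q-Q_i$ for all $i$. Then $Q-\varepsilon\ell^2$ is a common majorant of smaller trace, which is impossible. Hence the $V_i$ span $W$.
\end{proof}

\subsection{Exterior angles}

Given $x_1,\ldots,x_r\in M$, not necessarily distinct, and $z_1,\ldots,z_r\in\R$, set
\begin{equation}\label{Ci}
C_i=\big\{\xi\in T_{x_i}M:\ \la\xi,\log_{x_i}x_j\ra\le z_j-z_i\ \text{ for all }j\big\}.
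\end{equation}
When all $z_j$ vanish, $\gamma(C_i)$ is the normalized exterior angle of the configuration at $x_i$.

\begin{theo}\label{finite}
If $M$ is a simply connected symmetric space of nonpositive curvature, then
\begin{equation}\label{angles}
\sum_{i=1}^r\gamma(C_i)\ge1 .
\end{equation}
\end{theo}

\begin{proof}
We first reduce to the case $M=P_N$. The statement passes to complete totally geodesic submanifolds, because the vectors $\log_{x_i}x_j$ are unchanged and an orthogonal projection maps $\gamma$ to $\gamma$. It is also invariant under scaling of the metric, since the $z_j$ are arbitrary. By Lemma \ref{embed}, the case of $P_N$ therefore gives the statement for every product (\ref{product}) with rational $c_1,\ldots,c_s$. The maps $\log_x$ of such a product do not depend on the $c_l$. So $C_i$, viewed as a set of covectors, does not depend on them either, and its Gaussian measure is a continuous function of them. The statement follows for all products (\ref{product}), and hence for $M$.

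Now let $M=P_N$. Apply Lemma \ref{major} on $W=(\R^N)^{\otimes k}$ to the forms
\begin{equation*}
Q_j(v)=e^{-\sqrt k\,z_j}\,h_{x_j}^{\otimes k}(v,v).
\end{equation*}
We obtain subspaces $V_{i,k}$ with
\begin{equation}\label{dimsum}
\sum_{i=1}^r\frac{\dim V_{i,k}}{N^k}\ge1 .
\end{equation}
It remains to prove, for each $i$, that
\begin{equation}\label{claim}
\limsup_{k\to\infty}\frac{\dim V_{i,k}}{N^k}\le\gamma(C_i).
\end{equation}

Fix $i$ and equip $W$ with the inner product $h_{x_i}^{\otimes k}$. Let $\Pi$ be the orthogonal projection onto $V_{i,k}$, so that $\|\Pi\|_2^2=N^{-k}\dim V_{i,k}$. Put $w_j=\log_{x_i}x_j$, and consider the self-adjoint operators
\begin{equation*}
Y_j=\Theta_k(w_j)-(z_j-z_i).
\end{equation*}
By (\ref{power}), the norms $\|Y_j\|_2$ are bounded by a constant $K$ independent of $k$, and the inequality $Q_j\le Q_i$ on $V_{i,k}$ reads
\begin{equation*}
\big\la v,e^{\sqrt k\,Y_j}v\big\ra\le|v|^2,\qquad v\in V_{i,k}.
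\end{equation*}
Let $\delta>0$. The spectral theorem gives
\begin{equation}\label{tails}
\big\|\mathbf 1_{(\delta,\infty)}(Y_j)\,\Pi\big\|_2\le e^{-\delta\sqrt k/2},\qquad
\big\|\mathbf 1_{(-\infty,-1/\delta)}(Y_j)\big\|_2\le K\delta .
\end{equation}

Choose $f\in C_c^\infty(\R)$ with $0\le f\le1$, equal to $1$ on $[-1/\delta,\delta]$ and to $0$ on $[2\delta,\infty)$. Set $F=f(Y_1)\cdots f(Y_r)$. We have
\begin{equation*}
1-F=\sum_{j=1}^rf(Y_1)\cdots f(Y_{j-1})\big(1-f(Y_j)\big),
\end{equation*}
and each $f(Y_j)$ has operator norm at most one. So (\ref{tails}) yields
\begin{equation}\label{PiF}
\|\Pi\|_2\le\|F\Pi\|_2+\sum_{j=1}^r\big\|(1-f(Y_j))\Pi\big\|_2\le\|F\|_2+r\big(e^{-\delta\sqrt k/2}+K\delta\big).
\end{equation}
Applying Lemma \ref{clt} to the $2r$ factors of $F^*F$, we get
\begin{align*}
\lim_{k\to\infty}\|F\|_2^2&=\int\prod_{j=1}^rf\big(\la\xi,w_j\ra-z_j+z_i\big)^2d\gamma(\xi)\\
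&\le\gamma\big\{\xi:\ \la\xi,w_j\ra\le z_j-z_i+2\delta\text{ for all }j\big\}.
\end{align*}
The last set decreases to $C_i$ as $\delta\to0$. Letting first $k\to\infty$ and then $\delta\to0$ in (\ref{PiF}), we obtain (\ref{claim}). Together with (\ref{dimsum}), this proves (\ref{angles}).
\end{proof}

\section{Localization on a submanifold}

We now apply Theorem \ref{finite} to random points of $\Sigma$. As their number grows, the resulting integral over $TM|_\Sigma$ concentrates on the set of vectors $\nabla u+\eta$ with $(x,\eta)\in\cC_u$. The symmetry of $M$ is not used again in this section.

For $x\in\Sigma$ and $\xi\in T_xM$, define
\begin{equation*}
\phi_{x,\xi}(y)=\la\xi,\log_xy\ra-u(y)+u(x),\qquad
v(x,\xi)=\vol\big\{y\in\Sigma:\ \phi_{x,\xi}(y)>0\big\}.
\end{equation*}
Write $\xi=\nabla u+\eta+p$ with $\eta\in N_x\Sigma$ and $p\in T_x\Sigma$, and put $S=\nabla^2u+A_\eta$. Let $\exp^\Sigma$ be the exponential map of the induced metric on $\Sigma$. For $w\in T_x\Sigma$ we have $\log_x(\exp_x^\Sigma w)=w+\frac12\II(w,w)+O(|w|^3)$, and so
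\begin{equation}\label{taylor}
\phi_{x,\xi}(\exp^\Sigma_xw)=\la p,w\ra-\tfrac12S(w,w)+O(|w|^3),
\end{equation}
locally uniformly in $\xi$. Taking $p=0$ shows that $S\ge0$ on $\cC_u$.

The proof of Theorem \ref{gauss} rests on two lemmas. The first is proved in the Appendix.

\begin{lem}\label{cap}
There is a constant $c>0$, depending only on the immersion and on $u$, such that for all $x$, $\eta$ and $p$,
\begin{equation*}
v(x,\nabla u+\eta+p)\ge c\left(\frac{\min(1,|p|)}{1+|\eta|}\right)^d .
\end{equation*}
\end{lem}

\begin{lem}\label{blow}
For each $(x,\eta)\in N\Sigma$ there is a measurable function $m:T_x\Sigma\to[0,\infty]$ such that
\begin{equation}\label{liminf}
\liminf_{\lambda\to\infty}\lambda\,v\big(x,\nabla u+\eta+\lambda^{-1/d}q\big)\ge m(q)
\end{equation}
for all $q$, and
\begin{equation}\label{mass}
\int_{T_x\Sigma}e^{-m(q)}dq=\mathbf 1_{\cC_u}(x,\eta)\,\det S .
\end{equation}
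\end{lem}

\begin{proof}
If $(x,\eta)\notin\cC_u$, then $\phi_{x,\nabla u+\eta}$ is positive somewhere. Hence $v(x,\xi)$ is bounded below by a positive constant for $\xi$ near $\nabla u+\eta$, and we take $m=\infty$.

If $(x,\eta)\in\cC_u$, we take
\begin{equation*}
m(q)=\vol\big\{w\in T_x\Sigma:\ 2\la q,w\ra>S(w,w)\big\}.
\end{equation*}
Substituting $\lambda^{-1/d}w$ for $w$ and $\lambda^{-1/d}q$ for $p$ in (\ref{taylor}), we obtain (\ref{liminf}) from Fatou's lemma.

Suppose that $S$ is singular and $q\ne0$. The set defining $m(q)$ is open and nonempty. It is mapped into itself by translation by any $e\in\ker S$ with $\la q,e\ra\ge0$. So $m(q)=\infty$, and both sides of (\ref{mass}) vanish.

If $S>0$, the set is the ellipsoid $|S^{1/2}w-S^{-1/2}q|<|S^{-1/2}q|$. With $\omega_d$ the volume of the unit ball in $\R^d$, this gives
\begin{equation*}
m(q)=\omega_d\,|S^{-1/2}q|^d(\det S)^{-1/2}.
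\end{equation*}
Since $\int_{\R^d}e^{-\omega_d|q|^d}dq=1$, a linear change of variables proves (\ref{mass}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Let $V=\vol(\Sigma)$. Choose $x_1,\ldots,x_r\in\Sigma$ independently and uniformly, and put $z_j=u(x_j)$. A vector $\xi\in T_{x_i}M$ lies in $C_i$ exactly when $\phi_{x_i,\xi}(x_j)\le0$ for all $j\ne i$. Taking expectations in (\ref{angles}), we get
\begin{equation*}
1\le\frac rV\int_\Sigma\int_{T_xM}\Big(1-\frac{v(x,\xi)}V\Big)^{r-1}d\gamma(\xi)\,d\vol_\Sigma(x).
\end{equation*}
With $\lambda=(r-1)/V$, it follows that
\begin{equation}\label{Ilambda}
1\le\limsup_{\lambda\to\infty}\frac1{(2\pi)^{n/2}}\int_{N\Sigma}\int_{T_x\Sigma}\lambda\,e^{-\lambda v(x,\nabla u+\eta+p)}\,e^{-\frac12\left(|\nabla u+p|^2+|\eta|^2\right)}\,dp\,d\eta\,d\vol_\Sigma .
\end{equation}

On the region $|p|>1$, Lemma \ref{cap} bounds $\lambda e^{-\lambda v}$ by $\lambda\exp(-c\lambda(1+|\eta|)^{-d})$. This tends to zero pointwise and is at most $c^{-1}(1+|\eta|)^d$. By dominated convergence, this region contributes nothing to the limit.

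On the region $|p|\le1$, substitute $p=\lambda^{-1/d}q$, so that $\lambda\,dp=dq$. By Lemma \ref{cap}, the integrand is bounded by
\begin{equation*}
\exp\Big(-\frac{c|q|^d}{(1+|\eta|)^d}-\frac{|\eta|^2}2\Big),
\end{equation*}
which is integrable in $(x,\eta,q)$. The reverse Fatou lemma and (\ref{liminf}) now bound the right hand side of (\ref{Ilambda}) by
\begin{equation*}
\frac1{(2\pi)^{n/2}}\int_{N\Sigma}e^{-\frac12\left(|\nabla u|^2+|\eta|^2\right)}\Big(\int_{T_x\Sigma}e^{-m(q)}dq\Big)\,d\eta\,d\vol_\Sigma .
\end{equation*}
By (\ref{mass}), this is the left hand side of (\ref{G}).
\end{proof}

\section{Total curvature and some applications}

In this section we specialize Theorem \ref{gauss}. We begin with $u=0$, treat hypersurfaces, and then settle the equality case of Theorem \ref{main}.

\subsection{The Chern-Lashof inequality}

Define two subsets of the unit normal bundle by
\begin{equation*}
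\cC=\cC_0\cap S\Sigma,\qquad \cD=\{(x,\nu)\in S\Sigma:\ A_\nu>0\}.
\end{equation*}
The set $\cC$ is compact and the set $\cD$ is open. The function $\det A_\eta$ is homogeneous of degree $d$ on fibres of dimension $n-d$, and
\begin{equation*}
\int_0^\infty\rho^{n-1}e^{-\rho^2/2}d\rho=\frac{(2\pi)^{n/2}}{\vol(S^{n-1})} .
\end{equation*}
In polar coordinates, Theorem \ref{gauss} with $u=0$ therefore becomes the first inequality in
\begin{equation}\label{chain}
\vol(S^{n-1})\le\int_{\cC\cap\cD}\det A_\nu\le\int_{\cD}\det A_\nu\le\frac12\int_{S\Sigma}|\det A_\nu| .
\end{equation}
The last inequality holds because $\cD$ and $-\cD$ are disjoint. This proves $\tau(\Sigma)\ge2$.

The same computation gives
\begin{equation}\label{tauG}
\tau(\Sigma)=(2\pi)^{-n/2}\int_{N\Sigma}e^{-|\eta|^2/2}\,|\det A_\eta| .
\end{equation}
In particular, if $\Sigma$ lies in a totally geodesic submanifold of $M$, then $\tau(\Sigma)$ may be computed in that submanifold.

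\subsection{Hypersurfaces}

For hypersurfaces, we obtain strict inequality by applying (\ref{chain}) to a nearby hypersurface. Let $R$ be the curvature tensor of $M$.

\begin{lem}\label{strict}
If $d=n-1$ and $M$ is not Euclidean, then $\int_\cD\det A_\nu>\vol(S^{n-1})$.
\end{lem}

\begin{proof}
Here $S\Sigma$ is a double cover of $\Sigma$. The sets $\cC$ and $-\cC$ are disjoint. Otherwise $\log_x$ would immerse the closed manifold $\Sigma$ in the vector space $T_x\Sigma$ of the same dimension, for some $x$. So there is a smooth function $f$ on $S\Sigma$ which is odd under $\nu\mapsto-\nu$ and equals $1$ on an open neighbourhood $O$ of $\cC$.

The field $f\nu$ descends to $\Sigma$. For small $t>0$, the map $x\mapsto\exp_x(-tf\nu)$ is an immersion $\Sigma_t$, and we identify its unit normal bundle with $S\Sigma$ by continuity. A limit of contact pairs is a contact pair, so the contact set of $\Sigma_t$ lies in $O$ when $t$ is small. Over $O$, $\Sigma_t$ is a parallel hypersurface.

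At a point of $O$, use a parallel frame along the geodesic $s\mapsto\exp_x(-s\nu)$, and let $\mathcal R\le0$ be the Jacobi operator on its normal space. Let $J$ solve
\begin{equation*}
J''=-\mathcal RJ,\qquad J(0)=I,\qquad J'(0)=-A_\nu .
\end{equation*}
The shape operator of $\Sigma_t$ is $A_t=-J'J^{-1}$, and its volume element is $\det J$ times that of $\Sigma$. Applying (\ref{chain}) to $\Sigma_t$, we get
\begin{equation}\label{par}
\vol(S^{n-1})\le\int_{O\cap\{A_t>0\}}\det\big(-J'(t)\big).
\end{equation}

We have $A_s'=\mathcal R+A_s^2$. Where $A_s>0$, this gives $(A_s^{-1})'\ge-I$, so $A_s^{-1}$ stays bounded as $s$ decreases. Hence $A_t>0$ implies $A_s>0$ for all $s\in[0,t]$. At such points,
\begin{equation}\label{mono}
\frac d{ds}\log\det\big(-J'(s)\big)=\tr\big(\mathcal RA_s^{-1}\big)\le0 .
\end{equation}
Thus the right hand side of (\ref{par}) is at most $\int_\cD\det A_\nu$. By (\ref{mono}), it is strictly smaller for small $t>0$ if $R(\cdot,\nu)\nu\ne0$ at some point of $O\cap\cD$.

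Suppose there is no such point. The open set $O\cap\cD$ is nonempty by (\ref{chain}), and $\operatorname{Ric}(\nu,\nu)=0$ on it. The Ricci tensor is negative definite on the factor of noncompact type, so there $\nu$ lies in the parallel distribution $\mathcal E$ tangent to the Euclidean factor. Then $A_\nu X=\nabla_X\nu\in\mathcal E$ for all $X\in T\Sigma$. Since $A_\nu$ is invertible, $\mathcal E$ contains $T\Sigma$ as well as $\nu$. So $M$ is Euclidean, contrary to the hypothesis.
\end{proof}

\subsection{The equality case}

In higher codimension, equality forces $\Sigma$ into a totally geodesic submanifold of dimension $d+1$. The first step of the proof follows \cite{CL}.

\begin{lem}\label{reduce}
If $d\ge2$ and $\tau(\Sigma)=2$, then $\Sigma$ lies in a complete totally geodesic submanifold of $M$ of dimension $d+1$.
\end{lem}

\begin{proof}
All the inequalities in (\ref{chain}) are equalities. The set $\cD\setminus\cC$ is open, and so is the set on which $A_\nu$ is nondegenerate and indefinite. Both are therefore empty.

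Let $U\subset\Sigma$ be the projection of $\cD$, which is open and nonempty, and let $(x,\nu)\in\cD$. If some $A_\eta$ with $\eta\in N_x\Sigma$ were not a multiple of $A_\nu$, then $A_\eta-sA_\nu$ would be nondegenerate and indefinite for a suitable $s$. Consequently, on $U$,
\begin{equation*}
\II=-A\otimes\nu_0,
\end{equation*}
where $A>0$ and $\nu_0$ is a unit normal field. This field is smooth, being opposite to the mean curvature direction. Put $L=T\Sigma\oplus\R\nu_0$ over $U$.

Every unit normal $\nu$ with $\la\nu,\nu_0\ra>0$ belongs to $\cD$, and hence to $\cC$. Letting $\nu$ tend to an arbitrary unit vector orthogonal to $L_x$, we see that
\begin{equation}\label{inL}
\log_x\Sigma\subset L_x\qquad\text{for all }x\in U .
\end{equation}

Next we show that $L$ is parallel. Let $c$ be a geodesic of $\Sigma$ with $c(0)=x\in U$ and $c'(0)=X\neq0$, and let $b=\log_xc$. In normal coordinates of $M$ at $x$, the Christoffel symbols satisfy $\Gamma(0)=0$ and $(\partial_X\Gamma)(X,X)=0$. Therefore
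\begin{equation*}
b'''(0)=\nabla_{c'}\nabla_{c'}c'\big|_{0}=-\big(A(c',c')\big)'(0)\,\nu_0-A(X,X)\nabla_X\nu_0 .
\end{equation*}
By (\ref{inL}), this vector lies in $L_x$, so $\nabla_X\nu_0\in L_x$. Also $\nabla_XY\in L$ for vector fields $X,Y$ on $U$. Thus $L$ is a parallel subbundle of $TM|_U$.

It follows that $R(X,Y)$ preserves $L$ for all vector fields $X,Y$ on $U$, and so does its covariant derivative in any direction $Z\in T\Sigma$. Since $\nabla R=0$, we conclude that
\begin{equation*}
A(Z,X)\,R(\nu_0,Y)+A(Z,Y)\,R(X,\nu_0)
\end{equation*}
preserves $L$. Given $Y$, we can choose $X=Z\ne0$ with $A(Z,Y)=0$, because $d\ge2$. Hence $R(\nu_0,Y)$ preserves $L$ too, and $R(L_x,L_x)L_x\subset L_x$.

In a symmetric space, the exponential image of a subspace with this property is a complete totally geodesic submanifold \cite[Chapter IV, Theorem 7.2]{He}. By (\ref{inL}), $\exp_xL_x$ contains $\Sigma$.
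\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality $\tau(\Sigma)\ge2$ is (\ref{chain}). For a convex hypersurface $\Gamma$ we have $\int_\cD\det A_\nu=\int_\Gamma GK$, so (\ref{chain}) gives (\ref{TC}), and Lemma \ref{strict} gives its strictness.

Let $d\ge2$ and $\tau(\Sigma)=2$. By Lemma \ref{reduce}, $\Sigma$ is a hypersurface in a complete totally geodesic submanifold $M'$. This $M'$ is again a simply connected symmetric space of nonpositive curvature, and by (\ref{tauG}) we have $\tau(\Sigma)=2$ in $M'$. Lemma \ref{strict} and (\ref{chain}) show that $M'$ is Euclidean. The theorem of Chern and Lashof stated in the Introduction now shows that $\Sigma$ is embedded as a convex hypersurface of $M'$. The converse follows from the same theorem and (\ref{tauG}).
\end{proof}

\subsection{Mean curvature inequalities}

Let $H=\tr\II$ be the mean curvature vector, so that $\tr A_\eta=-\la H,\eta\ra$. In Euclidean space, the first corollary below is due to B.-Y. Chen \cite{Ch} and the second to Brendle \cite{Br}. We follow their computations, with Theorem \ref{gauss} in place of the surjectivity of a Gauss map.

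\begin{mcor}
If $M$ and $\Sigma$ are as in Theorem \ref{main}, then
\begin{equation*}
\int_\Sigma|H/d|^d\ge\vol(S^d).
\end{equation*}
\end{mcor}

\begin{proof}
On $\cC_0$ we have $\la H,\eta\ra\le0$ and $\det A_\eta\le|\la H,\eta\ra/d|^d$. Integrating over the normal spaces in (\ref{G}), we get
\begin{equation*}
1\le(2\pi)^{-\frac{d+1}2}\int_0^\infty t^de^{-t^2/2}dt\int_\Sigma|H/d|^d=\frac1{\vol(S^d)}\int_\Sigma|H/d|^d.\qedhere
\end{equation*}
\end{proof}

\begin{mcor}
If $M$ and $\Sigma$ are as in Theorem \ref{main}, then every positive $f\in C^\infty(\Sigma)$ satisfies
\begin{equation*}
\int_\Sigma f\Big(\log f+d+\frac d2\log4\pi\Big)-\int_\Sigma\frac{|\nabla f|^2}f-\int_\Sigma f|H|^2\le\Big(\int_\Sigma f\Big)\log\int_\Sigma f .
\end{equation*}
\end{mcor}

\begin{proof}
Since $\Sigma$ is closed and connected, there are $u\in C^\infty(\Sigma)$ and $\alpha\in\R$ with
\begin{equation}\label{pde}
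\operatorname{div}(f\nabla u)=f\log f-\frac{|\nabla f|^2}f-f|H|^2-\alpha f .
\end{equation}
Apply Theorem \ref{gauss} to $u/\sqrt2$ and rescale $\eta$ by the same factor. This gives
\begin{equation*}
1\le(4\pi)^{-n/2}\int_{\{\nabla^2u+A_\eta\ge0\}}e^{-\frac14\left(|\nabla u|^2+|\eta|^2\right)}\det(\nabla^2u+A_\eta).
\end{equation*}
The inequality $t\le e^{t-1}$ bounds the determinant by $\exp(\Delta u-\la H,\eta\ra-d)$. By (\ref{pde}), the integrand is therefore at most
\begin{equation*}
f\exp\Big(-\alpha-d-\Big|\frac{\nabla f}f+\frac{\nabla u}2\Big|^2-\Big|H+\frac\eta2\Big|^2\Big).
\end{equation*}
Integration in $\eta$ yields $\alpha+d+\frac d2\log4\pi\le\log\int_\Sigma f$. Multiply by $\int_\Sigma f$, and evaluate $\alpha\int_\Sigma f$ by integrating (\ref{pde}).
\end{proof}

\section*{Appendix}

Here we prove Lemma \ref{cap}. By compactness, there is an $r_0>0$, smaller than the injectivity radius of $\Sigma$, such that the Jacobian of $\exp_x^\Sigma$ is at least $\frac12$ on $|w|\le r_0$ for all $x\in\Sigma$. There is also a constant $C\ge1/r_0$ such that, for all $x$ and all $|w|\le r_0$,
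\begin{equation*}
\big|\log_x(\exp^\Sigma_xw)-w\big|\le C|w|^2,\qquad
\big|u(\exp_x^\Sigma w)-u(x)-\la\nabla u,w\ra\big|\le C|w|^2 .
\end{equation*}
Let $\xi=\nabla u+\eta+p$ with $p\ne0$, and set $C_1=C(1+\max|\nabla u|)$. Then
\begin{equation*}
\phi_{x,\xi}(\exp_x^\Sigma w)\ge\la p,w\ra-C_1\big(1+|\eta|+|p|\big)|w|^2 .
\end{equation*}
The right hand side is positive when
\begin{equation*}
\la p,w\ra\ge\tfrac12|p||w|,\qquad 0<|w|<\rho:=\frac{|p|}{2C_1(1+|\eta|+|p|)} .
\end{equation*}
These vectors fill a fixed fraction of the ball of radius $\rho$, and $\rho\le r_0$. Hence $v(x,\xi)\ge c'\rho^d$, with $c'>0$ depending only on $d$. Finally,
\begin{equation*}
\rho\ge\frac{\min(1,|p|)}{4C_1(1+|\eta|)},
\end{equation*}
which gives the estimate of Lemma \ref{cap}. \qed

\begin{thebibliography}{99}

\bibitem{BGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of Nonpositive Curvature}, Progr. Math. 61, Birkh\"auser, 1985.

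\bibitem{Be} R. J. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, \emph{Amer. J. Math.} 131 (2009), 1485--1524.

\bibitem{BMZ} J.-M. Bismut, X. Ma and W. Zhang, Asymptotic torsion and Toeplitz operators, \emph{J. Inst. Math. Jussieu} 16 (2017), 223--349.

\bibitem{BZ} J.-M. Bismut and W. Zhang, \emph{An Extension of a Theorem by Cheeger and M\"uller}, Ast\'erisque 205, 1992.

\bibitem{Br} S. Brendle, The logarithmic Sobolev inequality for a submanifold in Euclidean space, \emph{Comm. Pure Appl. Math.} 75 (2022), 449--454.

\bibitem{Ch} B.-Y. Chen, On the total curvature of immersed manifolds, I, \emph{Amer. J. Math.} 93 (1971), 148--162.

\bibitem{CL} S. S. Chern and R. K. Lashof, On the total curvature of immersed manifolds, \emph{Amer. J. Math.} 79 (1957), 306--318.

\bibitem{De} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, \emph{Ann. Inst. Fourier} 35 (1985), 189--229.

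\bibitem{Eb} P. Eberlein, \emph{Geometry of Nonpositively Curved Manifolds}, University of Chicago Press, 1996.

\bibitem{FL} H. Feng and M. Li, Superconnections and an intrinsic Gauss-Bonnet-Chern formula for Finsler manifolds, arXiv preprint, 2016.

\bibitem{FZ} H. Feng and W. Zhang, Flat vector bundles and open coverings, arXiv:1603.07248.

\bibitem{Gh} M. Ghomi, Isoperimetric and total curvature inequalities in Cartan-Hadamard manifolds with nullity, arXiv:2605.24638.

\bibitem{GS} M. Ghomi and J. Spruck, Total curvature and the isoperimetric inequality in Cartan-Hadamard manifolds, \emph{J. Geom. Anal.} 32 (2022), Paper No. 50.

\bibitem{He} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

\bibitem{Kl} B. Kleiner, An isoperimetric comparison theorem, \emph{Invent. Math.} 108 (1992), 37--47.

\bibitem{Ko} N. Koike, Theorems of Gauss-Bonnet and Chern-Lashof types in a simply connected symmetric space of non-positive curvature, \emph{Tokyo J. Math.} 26 (2003).

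\bibitem{Ku} G. Kuperberg, A tracial quantum central limit theorem, \emph{Trans. Amer. Math. Soc.} 357 (2005), 459--471.

\bibitem{LLX} J. Li, Z. Lin and L. Xu, A total curvature estimate of closed hypersurfaces in non-positively curved symmetric spaces, preprint.

\bibitem{MQ} V. Mathai and D. Quillen, Superconnections, Thom classes, and equivariant differential forms, \emph{Topology} 25 (1986), 85--110.

\bibitem{St} N. Stott, Maximal lower bounds in the L\"owner order, arXiv preprint, 2016.

\bibitem{WS} T. J. Willmore and B. A. Saleemi, The total absolute curvature of immersed manifolds, \emph{J. London Math. Soc.} 41 (1966), 153--160.

\end{thebibliography}

\end{document}
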